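\documentclass{amsart}
\usepackage{amssymb,amsmath}

\title[Uniform mixing and inviscid limit for the stochastic NLS equation]{Uniform mixing and uniqueness of the inviscid limit for the weakly damped stochastic non-linear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Pc{\mathcal P}
\def\Sc{\mathcal S}
\def\Hc{\mathcal H}
\def\Lc{\mathcal L}
\def\Fc{\mathcal F}
\def\Ec{\mathcal E}
\def\Gc{\mathcal G}
\def\Vc{\mathcal V}
\def\Ac{\mathcal A}
\def\Dc{\mathcal D}
\def\Ent{\operatorname{Ent}}
\renewcommand{\i}{\mathrm{i}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}
\maketitle

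\noindent\textbf{Abstract}:
We consider the one-dimensional cubic Schr\"odinger equation, focusing or defocusing, with a damping of size $\alpha$ and an additive noise of size $\sqrt\alpha$. The nonlinearity is of order one. The noise is white in time, and its spatial spectrum is positive with an integer power tail. We prove that the equation mixes exponentially at a rate proportional to $\alpha$, which is the optimal order. We then prove that, as $\alpha\to0$, the whole family of stationary measures converges in total variation. The limit is an invariant measure of the conservative equation, and it is equivalent to a Gaussian measure. The proof needs neither action-angle variables nor an ergodic hypothesis, and it also applies to saturable nonlinearities.

\section*{Introduction}

In many of its physical applications, the non-linear Schr\"odinger (NLS) equation describes a system which is only nearly conservative. In a long optical fibre, for instance, small losses are compensated by amplifiers, and these add noise \cite{FKLT}. This leads to the problem
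\begin{equation}\label{EqIntro}
\left\{
\begin{array}{ll}
du+\alpha u\,dt-\i\Delta u\,dt-\i F(u)\,dt=\sqrt{2\alpha}\,b\,dW,& x\in(0,1),\ t>0,\\
u(t,0)=u(t,1)=0,&
\end{array}
\right.
\end{equation}
where $F(u)=\pm|u|^2u$ and $\alpha>0$ is small. The factor $\sqrt{2\alpha}$ makes the mean mass in a stationary regime independent of $\alpha$.

For fixed $\alpha$, Debussche and Odasso \cite{DO} proved that the focusing equation has a unique stationary measure $\nu_\alpha$, and that it mixes at any polynomial rate, if sufficiently many modes are forced. Polynomial mixing has since been established for other powers \cite{GL}, on the whole line \cite{NP}, and on the three-dimensional torus with a noise of finite rank \cite{LLS}. Exponential mixing is known for bounded degenerate noises \cite{CXZ}. In all these works the damping is fixed.

Two questions arise when $\alpha\to0$. The first is whether the stationary regime is reached on the time scale $1/\alpha$ of the damping. The second is whether this regime has a limit. The conservative equation has a great many invariant measures, and one would like to know whether a vanishing damping and forcing select one of them. This is the problem of the inviscid limit, in the form proposed by Kuksin \cite{K04}; see also \cite{KSbook}.

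For the NLS equation with a viscous damping, Kuksin and Shirikyan \cite{KS04} showed that the stationary measures are tight and that their accumulation points are invariant under the conservative flow. For the KdV equation, Kuksin and Piatnitski \cite{KP} and Kuksin \cite{K10} described the accumulation points by means of an averaged equation. These results concern subsequences. Uniqueness of the limit is known for linear equations \cite{BCG}, for equations whose nonlinearity vanishes with $\alpha$ \cite{HK}, and for some finite-dimensional systems \cite{MP}. It is immediate when damping and noise are tuned to preserve a Gibbs measure, as in \cite{LMW}, \cite{CFL}. Mixing at the rate $\alpha$ has been proved for a class of finite-dimensional systems in \cite{BL}. To our knowledge, neither question has been answered for a partial differential equation with a nonlinearity of order one, out of equilibrium.

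We answer both questions for \eqref{EqIntro} when $b$ is non-degenerate and behaves like $(-\Delta)^{-m/2}$ at high frequencies, $m\geq2$ being any integer. Finitely many coefficients of $b$ can be prescribed freely, and nothing is assumed to be small except $\alpha$.

A coupling of trajectories is poorly suited to this problem, since the conservative flow acts for a time $1/\alpha$ and separates nearby solutions. We work with densities instead. Zhidkov \cite{Z} attached an invariant measure to each conservation law of the cubic equation. We choose the one whose high frequencies match the noise. Any functional of the form $\int\psi(f)d\rho$, where $f$ is a density with respect to this measure $\rho$, is then left unchanged by the conservative flow. Its evolution is therefore governed by estimates which do not contain $\alpha$. At equilibrium this cancellation is the basis of \cite{LMW} and \cite{CFL}. Here $\rho$ is not stationary, and three different choices of $\psi$ give a Lyapunov structure, a minorization, and an averaging theorem.

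The method has limits. We do not treat noises of finite rank or with a faster than polynomial decay, and we obtain no rate for the convergence of $\nu_\alpha$.

Section 1 contains the notation and the statements. In section 2 we deduce them from several intermediate results, which are proved in sections 3 to 6.

\section{Notation and Main results}

Let $A=-\Delta$ with Dirichlet conditions. Its eigenvalues are $\lambda_n=(n\pi)^2$, $n\geq1$, and its eigenfunctions are $e_n=\sqrt2\sin(n\pi x)$. We denote by $P_N$ the projector on the first $N$ modes, and $Q_N=I-P_N$. For $u=\sum u_ne_n$ we set
$$
\norm u_k^2=\sum_n\lambda_n^k|u_n|^2,\qquad H^k=D(A^{k/2}).
$$
These spaces are regarded as real Hilbert spaces. Thus $H^0=L^2(0,1)$ and $H^1=H^1_0(0,1)$. The elements of $H^k$ are identified with odd $2$-periodic functions. The sup norm is written $|\cdot|_\infty$.

The equation reads
\begin{equation}\label{Eq}
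du+\alpha u\,dt+\i Au\,dt-\i F(u)\,dt=\sqrt{2\alpha}\,b\,dW,\qquad 0<\alpha\leq1.
\end{equation}
Here $W=\sum\beta_ne_n$, and the $\beta_n$ are independent complex Brownian motions with $\E|\beta_n(t)|^2=t$. We assume that $be_n=b_ne_n$ and that, for an integer $m$ and some $\kappa>0$,
\begin{equation}\label{Hb}
b_n>0\ \text{ for all }n,\qquad b_n^{-2}=\kappa\lambda_n^m+O(\lambda_n^{m-1}).
\end{equation}
We consider two types of nonlinearity.
\begin{itemize}
\item[(C)] $F(u)=\pm|u|^2u$ and $m\geq2$.
\item[(S)] $F(u)=G'(|u|^2)u$, where $G\in C^1(\R^+;\R)$, $G(0)=0$, the function $F$ is Lipschitz on $\C$, and $m=1$.
\end{itemize}
An example of (S) is the saturable nonlinearity $|u|^2u/(1+|u|^2)$.

We put $X=H^{m-1}$. An integer $k$ is called \emph{admissible} if $1\leq k\leq m-1$ in case (C), and if $k=0$ in case (S). For such $k$, the operator $b$ is Hilbert--Schmidt from $H^0$ to $H^k$, and $F$ is Lipschitz on bounded subsets of $H^k$. Equation \eqref{Eq} then has unique global mild solutions in $H^k$ (see Lemma \ref{Lsplit}). They define a Markov semigroup $(\Pc_t)$. We denote by $\Phi_t$ the flow of the conservative equation
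\begin{equation}\label{NLS}
\partial_tu+\i Au-\i F(u)=0.
\end{equation}

Let $\gamma$ be the Gaussian measure on $X$ under which the $u_n$ are independent circular Gaussian variables with $\E|u_n|^2=b_n^2$. It is the stationary measure of \eqref{Eq} when $F=0$. We write $\Ent(\eta|\gamma)$ for the relative entropy, and
$$
\norm{\eta-\eta'}_{var}=\sup_\Gamma|\eta(\Gamma)-\eta'(\Gamma)|,\qquad
\norm{\eta-\eta'}_W=\sup_\varphi\Big|\int\varphi\,d(\eta-\eta')\Big|.
$$
The last supremum is over the functions which are bounded by $1$ and $1$-Lipschitz on $L^2(0,1)$. Unless otherwise stated, constants may depend on $b$ and $F$, but not on $\alpha$.

\begin{Theorem}\label{Thmix}
Assume \eqref{Hb} and (C). For each $\alpha\in(0,1]$, the semigroup $(\Pc_t)$ has a unique stationary probability measure $\nu_\alpha$ on $H^1$. It is equivalent to $\gamma$. There exist $C,c,p>0$, independent of $\alpha$, such that for all $t\geq0$
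\begin{align}
\norm{\Pc_t^*\eta-\nu_\alpha}_{var}&\leq Ce^{-c\alpha t}\Big(1+\Ent(\eta|\gamma)+\int\norm u_{m-1}^p\,d\eta\Big),\label{Ma}\\
\norm{\Pc_t^*\delta_u-\Pc_t^*\delta_{u'}}_{var}&\leq Ce^{-c\alpha t}\big(1+\norm u_m+\norm{u'}_m\big)^p,\label{Mb}\\
\norm{\Pc_t^*\delta_u-\nu_\alpha}_W&\leq C\alpha^{-p}e^{-c\alpha t}\big(1+\norm u_1\big)^p.\label{Mc}
\end{align}
Here $\eta$ is any probability measure on $X$, $u,u'\in H^m$ in \eqref{Mb}, and $u\in H^1$ in \eqref{Mc}.
\end{Theorem}

\begin{Theorem}\label{Thlim}
Under the same assumptions, there exists a probability measure $\nu_0$ on $X$ such that
$$
\lim_{\alpha\to0}\norm{\nu_\alpha-\nu_0}_{var}=0.
$$
The measure $\nu_0$ is invariant under $\Phi_t$ and equivalent to $\gamma$.
\end{Theorem}

\begin{Theorem}\label{ThS}
Assume \eqref{Hb} and (S). For each $\alpha\in(0,1]$, there is a unique stationary measure $\nu_\alpha$ which is absolutely continuous with respect to $\gamma$. It is equivalent to $\gamma$. The estimates \eqref{Ma}, \eqref{Mb} and the conclusions of Theorem \ref{Thlim} hold.
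\end{Theorem}

\begin{Remark}
The order of the rate cannot be improved. With $B=\sum b_n^2$, Ito's formula gives
$$
\E\norm{u(t)}_0^2=B+e^{-2\alpha t}\big(\norm{u(0)}_0^2-B\big),
$$
and $\E\norm{u(t)}_0^4$ is bounded uniformly in $t$ and $\alpha$. By the Cauchy--Schwarz inequality, the left-hand side of \eqref{Mb} is at least $c(u,u')e^{-4\alpha t}$, with $c(u,u')>0$, whenever $\norm u_0\neq\norm{u'}_0$. We do not know whether the factor $\alpha^{-p}$ in \eqref{Mc} can be removed. It costs a factor $\log(1/\alpha)$ in the mixing time.
\end{Remark}

\begin{Remark}
In \cite{DO}, the operator $b$ is diagonal and Hilbert--Schmidt with values in $H^3$. The operators satisfying \eqref{Hb} with $m\geq4$ form a dense subset of those with nonnegative coefficients in this class. Since $\nu_0$ is equivalent to $\gamma$, its support is the whole of $X$, and its projection on finitely many modes has an almost everywhere positive density.
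\end{Remark}

The strategy is as follows. We approximate \eqref{Eq} by a scheme which alternates the flow $\Phi_t$ with an Ornstein--Uhlenbeck process, so that only the latter has to be estimated. The entropy of the law of the solution turns out to be a Lyapunov functional. A logarithmic estimate shows that a law of bounded entropy spreads, in a time $1/\alpha$, over most of the space. These two facts give \eqref{Ma} and \eqref{Mb}. They also reduce Theorem \ref{Thlim} to times of order $1/\alpha$. On this scale we show that the density converges to the solution of a parabolic problem posed on the space of first integrals of \eqref{NLS}. This problem is well posed whatever that space may be, and the uniqueness of the limit follows. Finally, a Foias--Prodi estimate with polynomial constants extends the mixing to all initial data in $H^1$.

\section{Proof of Theorems \ref{Thmix}, \ref{Thlim} and \ref{ThS}}

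Except in the Foias--Prodi estimate, cases (C) and (S) are treated together. We use the slow time $\tau=\alpha t$ and put $\Sc_\tau=\Pc_{\tau/\alpha}$. The equation becomes
\begin{equation}\label{Eslow}
du+u\,d\tau+\alpha^{-1}\big(\i Au-\i F(u)\big)d\tau=\sqrt2\,b\,dW,
\end{equation}
with a new Wiener process $W$. Without the conservative terms, it reduces to
\begin{equation}\label{OU}
du+u\,d\tau=\sqrt2\,b\,dW.
\end{equation}
In the real coordinates $x$ defined by $u_n=b_n(x_{n,1}+\i x_{n,2})/\sqrt2$, the measure $\gamma$ is a standard Gaussian measure, and \eqref{OU} has the generator $\Lc=\Delta_x-x\cdot\nabla$. The gradient $\nabla$ always refers to these coordinates, and $W^{1,2}(\gamma)$ is the corresponding Sobolev space. If $\varphi\in C^1(X)$, then $|\nabla\varphi|\leq C\norm{d\varphi}_{X'}$.

For $s>0$, let $\gamma_s$ be the image of $\gamma$ under $u\mapsto\sqrt s\,u$. Its formal density is $\exp(-\norm u_b^2/s)$, where $\norm u_b^2=\sum b_n^{-2}|u_n|^2$. We call $s$ the temperature. Equation \eqref{OU} sends $\gamma_{s(0)}$ to $\gamma_{s(\tau)}$, with
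\begin{equation}\label{temp}
s(\tau)=1-(1-s(0))e^{-2\tau}.
\end{equation}
Deterministic initial data will correspond to $s(0)=0$. A Gaussian reference measure with growing variance is also considered, for white noise, in \cite{FOW}.

\subsection{The conservative flow}

All that we need to know about \eqref{NLS} for the estimates in total variation is contained in the next statement. In case (C), its second part is a variant of the theorem of Zhidkov \cite{Z}. A proof is given in section 3.

\begin{Proposition}\label{Pflow}
(i) For each admissible $k$ there is a continuous polynomial $\Hc_k\geq1+\norm\cdot_k^2$ on $H^k$ which is conserved by \eqref{NLS}. For every integer $r\geq1$, it satisfies
\begin{equation}\label{lyap}
\Lc\Hc_k^r\leq-\Hc_k^r+C_r.
\end{equation}

(ii) Put $\Hc=\Hc_{m-1}$. There exists $V\in C^1(X)$ with $\Hc^{m+1}\leq V\leq C\Hc^{m+1}$ such that, for every $s>0$, the flow $\Phi_t$ preserves the probability measure
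$$
\rho_s=Z_s^{-1}e^{-V/s}\gamma_s.
$$
Moreover, $dV$ is Lipschitz on balls, with a constant which grows polynomially with the radius.
\end{Proposition}

We write $\rho=\rho_1$. For $h\in(0,1]$, let $u^h$ be the right-continuous process which solves \eqref{OU} on each interval $[jh,(j+1)h)$, and which jumps at the times $jh$, $j\geq1$, according to
$$
u^h(jh)=\Phi_{h/\alpha}\big(u^h(jh-)\big).
$$

\begin{Lemma}\label{Lsplit}
Let $k$ be admissible and $u_0\in H^k$. Equation \eqref{Eslow} has a unique global mild solution $u$ starting from $u_0$. For fixed $\alpha$, the process $u^h$ starting from $u_0$ converges to $u$ in probability as $h\to0$, in $H^k$ and uniformly on bounded intervals. Both $u$ and $u^h$ satisfy
\begin{align}
\E\,\Hc_k^r(u(\tau))&\leq e^{-\tau}\Hc_k^r(u_0)+C_r,\label{mom}\\
\P\Big(\sup_{[0,\tau]}\Hc_k(u)\geq K\Big)&\leq K^{-1}\big(\Hc_k(u_0)+C\tau\big).\label{max}
\end{align}
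\end{Lemma}

\subsection{A priori estimates}

For a probability measure $\eta$ on $X$ and $s\in(0,1]$, set $\Ec_s(\eta)=s\Ent(\eta|\gamma_s)$. We also set $\Ec_0(\delta_u)=\norm u_b^2$, and $\Ec_0=\infty$ on the other measures. With an integer $p_0$ chosen in section 3, define
$$
\Fc_s(\eta)=\Ec_s(\eta)+\int\Hc^{p_0}d\eta\geq1.
$$
The first estimate says that $\Fc_s$ is a Lyapunov functional on measures. It is related to the regularity theory of invariant measures in \cite{BR}.

\begin{Proposition}\label{Pent}
There exists $K_1\geq1$ such that, for all $s(0)\in[0,1]$, all $\eta$ and all $\tau\geq0$,
$$
\Fc_{s(\tau)}(\Sc_\tau^*\eta)\leq K_1e^{-\tau}\Fc_{s(0)}(\eta)+K_1.
$$
The same bound holds for the law of $u^h(\tau)$, uniformly in $h$.
\end{Proposition}

The second one is a lower bound. It is proved in section 4.

\begin{Proposition}\label{Pmin}
For all $K,\delta>0$ there exists $\varepsilon(K,\delta)>0$ with the following property. If $s(0)\in[\frac12,1]$ and $\Fc_{s(0)}(\eta)\leq K$, then for every Borel set $\Gamma\subset X$
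$$
\Sc_1^*\eta(\Gamma)\geq\varepsilon(K,\delta)\big(\rho_{s(1)}(\Gamma)-\delta\big).
$$
\end{Proposition}

\subsection{Uniform mixing}

We now remove from two laws, again and again, a fixed proportion of their common part. This way of coupling densities is familiar for hyperbolic maps \cite{Y}.

\begin{Proposition}\label{Pmix}
There exist $C,c>0$ such that, for all $s\in[0,1]$, all $\eta,\eta'$ and all $\tau\geq0$,
$$
\norm{\Sc_\tau^*\eta-\Sc_\tau^*\eta'}_{var}\leq Ce^{-c\tau}\max\big(\Fc_s(\eta),\Fc_s(\eta')\big).
$$
\end{Proposition}

\begin{proof}
Both measures have the same temperature \eqref{temp} at each time, and we omit it from the notation. If $\tilde\eta\leq2\eta$ are probability measures at a positive temperature, then
\begin{equation}\label{dom}
\Fc(\tilde\eta)\leq2\Fc(\eta)+3.
\end{equation}
Indeed, their densities satisfy $\tilde g\log\tilde g\leq2g\log_+(2g)$, and $g\log_+g\leq g\log g+e^{-1}$.

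Put
$$
K_2=2(2K_1^2+K_1)+3,\qquad T=\log K_2\geq1,\qquad\theta=\min\Big(\frac12,\ \frac14\,\varepsilon\big(2K_1,\tfrac14\big)\Big).
$$
Suppose first that $\Fc(\eta),\Fc(\eta')\leq K_2$. At time $T$ the temperature exceeds $1/2$, and both functionals are at most $2K_1$. Hence the measures $\zeta=\Sc_{T+1}^*\eta$ and $\zeta'=\Sc_{T+1}^*\eta'$ satisfy the lower bound of Proposition \ref{Pmin} with $\delta=1/4$. Their functionals are at most $2K_1^2+K_1$.

For any Borel set, either the set or its complement has reference measure at least $1/2$. Both $\zeta$ and $\zeta'$ give it mass at least $\theta$. Thus $\norm{\zeta-\zeta'}_{var}\leq1-\theta$, and we can write
$$
\zeta=\theta\zeta_0+(1-\theta)\eta_1,\qquad\zeta'=\theta\zeta_0+(1-\theta)\eta_1',
$$
with probability measures $\zeta_0,\eta_1,\eta_1'$. Since $\eta_1\leq2\zeta$ and $\eta_1'\leq2\zeta'$, \eqref{dom} gives $\Fc(\eta_1),\Fc(\eta_1')\leq K_2$. By induction, the distance at time $j(T+1)$ is at most $(1-\theta)^j$.

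For general $\eta,\eta'$, Proposition \ref{Pent} brings us to this case at the time $\log\max(\Fc(\eta),\Fc(\eta'))$. The distance is nonincreasing in time, so the result holds with $c=-(T+1)^{-1}\log(1-\theta)\leq1$.
\end{proof}

\subsection{Averaging}

The next result is proved in section 5, where the limit is also described.

\begin{Proposition}\label{Pav}
For each $\tau>0$, the measure $\Sc_\tau^*\rho$ converges in total variation, as $\alpha\to0$, to a probability measure $\bar\rho_\tau$ which is invariant under $\Phi_t$.
\end{Proposition}

\subsection{The Foias--Prodi estimate}

To pass from laws of finite entropy to arbitrary initial data, we need a stability estimate whose constants are polynomial in $t$ and $1/\alpha$. It is proved in section 6.

\begin{Proposition}\label{PFP}
Assume (C). There exist $K_0,q,C>0$ such that, if $K\geq K_0$, $t\leq\sqrt K$ and $\alpha^{-1}\leq\sqrt K$, then for all $u_0,u_0'\in H^1$
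$$
\norm{\Pc_t^*\delta_{u_0}-\Pc_t^*\delta_{u_0'}}_W\leq CK^q\norm{u_0-u_0'}_0+CK^{-1/2}\big(\Hc_1(u_0)+\Hc_1(u_0')\big).
$$
\end{Proposition}

\subsection{Conclusion}

\noindent{\bf The stationary measure.}
By Proposition \ref{Pent}, $\Fc_1(\Sc_\sigma^*\gamma)$ is bounded in $\sigma$. Proposition \ref{Pmix}, applied to $\gamma$ and $\Sc^*_\sigma\gamma$, shows that $\Sc_\tau^*\gamma$ is a Cauchy family in total variation. Its limit $\nu_\alpha$ is stationary, and $\Fc_1(\nu_\alpha)\leq K_1$ by lower semicontinuity. Estimates \eqref{Ma} and \eqref{Mb} are now the cases $s=1$ and $s=0$ of Proposition \ref{Pmix}.

Any $\eta\ll\gamma$ is a limit in total variation of measures with finite $\Fc_1$. So $\Sc_\tau^*\eta\to\nu_\alpha$, and $\nu_\alpha$ is the only absolutely continuous stationary measure. Proposition \ref{Pmin} also gives
\begin{equation}\label{low}
\nu_\alpha(\Gamma)\geq\varepsilon(K_1,\delta)\big(\rho(\Gamma)-\delta\big)\quad\text{for all }\delta>0.
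\end{equation}
Therefore $\nu_\alpha$ is equivalent to $\rho$, hence to $\gamma$.

\medskip
\noindent{\bf The inviscid limit.}
Since $\Fc_1(\rho)<\infty$, we have $\norm{\Sc_\tau^*\rho-\nu_\alpha}_{var}\leq Ce^{-c\tau}$ for every $\alpha$. By Proposition \ref{Pav},
$$
\limsup_{\alpha\to0}\norm{\nu_\alpha-\bar\rho_\tau}_{var}\leq Ce^{-c\tau}.
$$
As $\tau$ is arbitrary, $(\nu_\alpha)$ is a Cauchy family as $\alpha\to0$. Its limit $\nu_0$ satisfies $\norm{\nu_0-\bar\rho_\tau}_{var}\leq Ce^{-c\tau}$, so it is invariant under $\Phi_t$. It is absolutely continuous and inherits \eqref{low}, so it is equivalent to $\gamma$. This proves Theorem \ref{ThS}. It will also give Theorem \ref{Thlim} once Theorem \ref{Thmix} is complete.

\medskip
\noindent{\bf Initial data in $H^1$.}
Assume (C). Let $u_0\in H^1$, let $K$ be as in Proposition \ref{PFP}, and put $M=\lceil K^{q+1}\rceil$. With $\xi$ of law $\gamma$, let $\eta$ be the law of
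$$
u_0'=P_Mu_0+M^{-1}P_M\xi+Q_M\xi.
$$
We have $\norm{u_0'}_1\leq\norm{u_0}_1+\norm\xi_1$ and $\norm{u_0-u_0'}_0\leq CM^{-1}(\norm{u_0}_1+\norm\xi_1)$. Moreover,
$$
\Ent(\eta|\gamma)\leq\norm{P_Mu_0}_b^2+2M\log M.
$$
Thus $\Fc_1(\eta)\leq C\big(K(1+\norm{u_0}_1)\big)^{q'}$ for some $q'\geq1$. Averaging Proposition \ref{PFP} over $\xi$, using Proposition \ref{Pmix}, and enlarging $q'$ if necessary, we get
$$
\norm{\Pc_t^*\delta_{u_0}-\nu_\alpha}_W\leq C(1+\norm{u_0}_1)^{q'}\big(K^{-1/2}+K^{q'}e^{-c\alpha t}\big).
$$
Take $K=C'\alpha^{-2}e^{2c'\alpha t}$ with $c'=c/(4q')$. This choice is allowed for all $t\geq0$ if $C'$ is large, and it yields \eqref{Mc}.

Finally, if $\nu$ is any stationary measure on $H^1$, then \eqref{Mc} and dominated convergence give $\nu=\Pc_t^*\nu\to\nu_\alpha$. Theorems \ref{Thmix} and \ref{Thlim} are proved.

\section{Proof of the a priori estimates}

\noindent{\bf The conservation laws}

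In case (C) we use the following classical fact \cite{FT}, \cite{Z}. For each $k\geq1$, smooth periodic solutions of \eqref{NLS} conserve a real functional
$$
E_k(u)=\norm u_k^2+R_k(u).
$$
Here $R_k$ is a finite linear combination of integrals of monomials in $u$, $\bar u$ and their derivatives. Each monomial has $2j$ factors, with $2\leq j\leq k+1$, and carries $2k+2-2j$ derivatives in all. After integrations by parts, no factor carries more than $k-1$ derivatives.

If $k\geq2$, at most two factors carry exactly $k-1$ derivatives, and the other ones can be estimated in $L^\infty$. So $R_k$ is a continuous polynomial on $H^{k-1}$, of degree at most $2k+2$. By density and local well-posedness, $E_k$ is conserved by all solutions in $H^k$.

In case (S) we only use the mass and $E_1=\norm u_1^2+R_1$, where $R_1=-\int G(|u|^2)dx$. The function $R_1$ is $C^1$ on $H^0$, with a Lipschitz differential.

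\medskip
\noindent{\bf Proof of Proposition \ref{Pflow} (i)}

In case (S), take $\Hc_0=1+\norm u_0^2$. In case (C), we estimate each monomial of $R_k$ by H\"older's inequality and the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
|\partial^lu|_{L^{2j}}\leq C\norm u_k^{a}\norm u_0^{1-a},\qquad a=\frac1k\Big(l+\frac12-\frac1{2j}\Big).
\end{equation}
The exponents of $\norm u_k$ add up to $(2k+1-j)/k<2$. Young's inequality then gives
$$
3|R_k(u)|+2|dR_k(u)[u]|\leq\norm u_k^2+C\norm u_0^{4k+2}.
$$
Set $\Hc_k=2E_k+C_0(1+\norm u_0^2)^{2k+1}$. For $C_0$ large, the last estimate implies
$$
\Hc_k\geq\norm u_k^2+(1+\norm u_0^2)^{2k+1},\qquad d\Hc_k(u)[u]\geq\tfrac32\Hc_k(u)-C.
$$
In particular, the flow $\Phi_t$ is globally defined on $H^k$.

Let $\Lambda=\Hc_k(u)^{1/(4k+2)}$, so that $\norm u_0\leq\Lambda$ and $\norm u_k\leq\Lambda^{2k+1}$. The right-hand side of \eqref{GN} is at most $C\Lambda^{1+2ka}$, and the product of these bounds over a monomial is $C\Lambda^{4k+2}$. If one factor $u$ is replaced by a unit vector $e$ of $H^k$, at least one power of $\Lambda$ is gained. The two other terms of $\Hc_k$ behave in the same way. Hence
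$$
|d\Hc_k(u)[e]|\leq C\Lambda^{-1}\Hc_k(u),\qquad|d^2\Hc_k(u)[e,e]|\leq C\Lambda^{-2}\Hc_k(u).
$$
Since $\sum b_n^2\norm{e_n}_k^2<\infty$, we obtain
$$
\Lc\Hc_k^r\leq-\tfrac32r\Hc_k^r+C_r\Lambda^{-2}\Hc_k^r,
$$
and \eqref{lyap} follows.

\medskip
\noindent{\bf Proof of Proposition \ref{Pflow} (ii)}

Define
$$
V(u)=\kappa R_m(u)+\sum_n\big(\kappa\lambda_n^m-b_n^{-2}\big)|u_n|^2+C_1\Hc(u)^{m+1}.
$$
By \eqref{Hb}, the series is a bounded quadratic form on $X$. For $C_1$ large, $V$ has the stated regularity and bounds. On $H^m$ we have
$$
E:=\norm\cdot_b^2+V=\kappa E_m+C_1\Hc^{m+1}.
$$

We prove the invariance by the argument of \cite{Z}. Let $\Phi^N_t$ be the flow of $\partial_tu+\i Au-\i P_NF(u)=0$ on $P_NX$. It preserves the mass and the Lebesgue measure. Fix $u\in X$ and put $u^N(t)=\Phi_t^NP_Nu$. As $F$ is Lipschitz on bounded sets, Gronwall's lemma shows that $u^N(t)\to\Phi_tu$ in $X$, uniformly on bounded intervals.

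In case (S), $E_1(u^N)$ is constant. In case (C), the conservation of $E_m$ and the orthogonality of $u^N$ to the range of $Q_N$ give
$$
\frac d{dt}E_m(u^N)=-dR_m(u^N)\big[\i Q_NF(u^N)\big].
$$
This tends to $0$ uniformly on bounded intervals. Indeed, $dR_m(u^N)$ is bounded in $X'$, and $F(u^N)$ converges uniformly to a continuous curve in $X$. Since $\Hc$ is continuous and conserved by $\Phi_t$, we conclude in both cases that
$$
\Delta_N(u):=E(\Phi_{-t}^NP_Nu)-E(P_Nu)\longrightarrow0.
$$

Let $\varphi\geq0$ be bounded and continuous. A change of variables on $P_NX$ gives
$$
\int\varphi(\Phi_t^NP_Nu)\,e^{-V(P_Nu)/s}d\gamma_s=\int\varphi(P_Nu)\,e^{-(V(P_Nu)+\Delta_N(u))/s}d\gamma_s.
$$
We use dominated convergence on the left and Fatou's lemma on the right, and find $\int\varphi\circ\Phi_t\,d\rho_s\geq\int\varphi\,d\rho_s$. The same inequality for $\sup\varphi-\varphi$ gives equality.

\medskip
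\noindent{\bf Proof of Lemma \ref{Lsplit}}

The jumps of $u^h$ do not change $\Hc_k$. Between the jumps, Ito's formula applies in $H^k$. Thus \eqref{lyap} gives \eqref{mom} for $u^h$, and \eqref{max} follows by optional stopping. Both estimates will pass to the limit.

Fix $\alpha$ and $T$. Let $U(\tau)=e^{-\i A\tau/\alpha}$ and $[\tau]=h\lfloor\tau/h\rfloor$, and set
$$
\tilde F(\tau,v)=\i\alpha^{-1}U(-\tau)F(U(\tau)v),\qquad v^h(\tau)=U(-[\tau])u^h(\tau).
$$
Then
$$
v^h(\tau)=u_0-\int_0^\tau v^h\,d\sigma+Y^h(\tau)+\sum_{1\leq j\leq\tau/h}\int_{(j-1)h}^{jh}\tilde F(\sigma,y_j(\sigma))\,d\sigma.
$$
Here $Y^h(\tau)=\sqrt2\int_0^\tau U(-[\sigma])b\,dW$, and $y_j$ solves $y'=\tilde F(\sigma,y)$ with $y_j((j-1)h)=v^h(jh-)$. By Doob's inequality, $Y^h$ converges in $L^2(\Omega;C([0,T];H^k))$ to $Y(\tau)=\sqrt2\int_0^\tau U(-\sigma)b\,dW$.

On the event $\Omega_{h,K}=\{\sup_{[0,T]}\Hc_k(u^h)\leq K\}$, the functions $v^h$ and $y_j$ stay in the ball of radius $\sqrt K$. On $[(j-1)h,jh)$, they differ by at most $C(\alpha,K)h$ plus the oscillation of $Y^h$. Modify $\tilde F$ outside the ball of radius $\sqrt K+1$ to obtain a globally Lipschitz function $\tilde F_K$, and let $v_K$ solve
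$$
v_K(\tau)=u_0+\int_0^\tau\big(\tilde F_K(\sigma,v_K)-v_K\big)d\sigma+Y(\tau).
$$
By Gronwall's lemma, $1_{\Omega_{h,K}}\sup_{[0,T]}\norm{v^h-v_K}_k\to0$ in probability. By \eqref{max}, $v_K$ therefore stays in the ball of radius $\sqrt K+1$ with probability at least $1-C(u_0,T)/K$. On this event, $U(\tau)v_K(\tau)$ is the mild solution of \eqref{Eslow}, which is unique. It remains to let $K\to\infty$.

\medskip
\noindent{\bf Proof of Proposition \ref{Pent}}

If $u$ solves \eqref{OU} and $s(\tau)>0$, then $v=u/\sqrt s$ solves
\begin{equation}\label{resc}
dv+s^{-1}v\,d\tau=\sqrt{2/s}\;b\,dW.
\end{equation}
This is \eqref{OU} up to a change of time. By the logarithmic Sobolev inequality \cite{Gr}, the entropy of $v$ relative to $\gamma$ is multiplied, between the times $\tau$ and $\tau+\sigma$, by at most
$$
\exp\Big(-2\int_\tau^{\tau+\sigma}\frac{d\tau'}{s(\tau')}\Big)=e^{-2\sigma}\frac{s(\tau)}{s(\tau+\sigma)}.
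$$
So, along \eqref{OU}, $\Ec_s$ is multiplied by at most $e^{-2\sigma}$. This remains true from the temperature $0$, since the entropy at time $\sigma$ of the solution starting from $u_0$ is $e^{-2\sigma}\norm{u_0}_b^2/s(\sigma)$.

The solution of \eqref{OU} at time $\sigma\leq1$ is $e^{-\sigma}u_0$ plus a centered Gaussian vector of size $O(\sqrt\sigma)$ in $X$. By Taylor's formula, there is an integer $p_0\geq m+1$ such that
$$
|e^{\sigma\Lc}V-V|\leq C\sigma\Hc^{p_0},\qquad0\leq\sigma\leq1.
$$
Let $\eta_\tau$ be the law of $u^h(\tau)$, and put $\Gc(\tau)=\Ec_{s(\tau)}(\eta_\tau)+\int Vd\eta_\tau$. We have shown that
$$
\Gc(jh+\sigma)\leq e^{-2\sigma}\Gc(jh)+C\sigma\int\Hc^{p_0}d\eta_{jh},\qquad0\leq\sigma<h,
$$
and the same holds for the left limit at $\sigma=h$.

On the other hand, $\int Vd\eta_\tau$ is finite by \eqref{mom}, so that for $\tau>0$
$$
\Gc=s\Ent(\eta_\tau|\rho_s)-s\log Z_s.
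$$
Since $\Phi_t$ is a bijection preserving $\rho_s$, the jumps do not change $\Gc$. Iterating and using \eqref{mom}, we find $\Gc(\tau)\leq Ce^{-\tau}\Fc_{s(0)}(\eta)+C$. As $V\geq0$, this and \eqref{mom} give the result for $u^h$. We let $h\to0$ and use the lower semicontinuity of the entropy.

\section{Proof of Proposition \ref{Pmin}}

We adapt the logarithmic estimate of Nash and Moser \cite{Mo}. It suffices to prove the lower bound for the law of $u^h(1)$, with a constant independent of $h$. It then passes to the limit for closed sets, and extends to Borel sets by inner regularity.

Write $s=s(\tau)\in[\frac12,1]$. Let $g_\tau$ be the density, with respect to $\gamma$, of the law of $u^h(\tau)/\sqrt s$. Set
$$
V_\tau(v)=s^{-1}V(\sqrt s\,v),\qquad w_\tau=e^{-V_\tau}\leq1,\qquad f_\tau=g_\tau/w_\tau.
$$
Up to normalization, $w_\tau\gamma$ is the image of $\rho_s$ under $u\mapsto u/\sqrt s$. Its mass is at least $z=\inf_{s\in[1/2,1]}Z_s>0$.

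Let $\ell\geq2$ be chosen later, and put
$$
\psi(f)=\log\frac{f+1}{f+e^{-\ell}},\qquad\phi_\tau=\frac{\psi(f_\tau)}{\ell},\qquad\Psi(\tau)=\int\phi_\tau w_\tau\,d\gamma.
$$
The function $\psi$ is decreasing on $\R^+$, and
\begin{equation}\label{psi}
0\leq\psi\leq\ell,\qquad|f\psi'|\leq1,\qquad(\psi')^2\leq\psi'',\qquad f^2\psi''\leq1.
\end{equation}
By Proposition \ref{Pflow}, the jumps do not change $\Psi$. Hence $\Psi$ is continuous, with values in $[0,1]$.

\medskip
\noindent{\bf A differential inequality}

Between two jumps, \eqref{resc} gives $\partial_\tau g=s^{-1}\Lc g$. Assume for the moment that $g$ is bounded above and below by positive constants at the beginning of the interval. It then remains so, and it is $C^1$ in $L^2(\gamma)$ at later times.

The function $(g,w)\mapsto w\psi(g/w)$ has the bounded partial derivatives $\psi'(f)$ and $\psi(f)-f\psi'(f)$. The functions $\psi(ge^{V_\tau})$ and $\psi'(ge^{V_\tau})$ have bounded derivatives with respect to $g$ and $V_\tau$ in the range considered, so they belong to $W^{1,2}(\gamma)$. With the notation $\nabla f=w^{-1}(\nabla g+g\nabla V_\tau)$, an integration by parts gives
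\begin{align*}
\ell\Psi'&=-\frac1s\int\psi''(f)\,\nabla f\cdot(\nabla f-f\nabla V_\tau)\,w\,d\gamma+\int\big(\psi(f)-f\psi'(f)\big)\partial_\tau w\,d\gamma\\
&\leq-\frac12\int|\nabla\psi(f)|^2w\,d\gamma+\int|\nabla V_\tau|^2w\,d\gamma+(\ell+1)\int|\partial_\tau w|\,d\gamma,
\end{align*}
where we used \eqref{psi}. The last two integrals are bounded, because $V$ and $dV$ grow polynomially.

Let $B$ be a closed ball of $X$ centered at $0$. On $B$ we have $w_\tau\geq w_B>0$. We use the Poincar\'e inequality
$$
D(\phi):=\inf_{a\in\R}\int_B(\phi-a)^2d\gamma\leq\int_B|\nabla\phi|^2d\gamma,\qquad\phi\in W^{1,2}(\gamma).
$$
For cylindrical $\phi$, it is the inequality of Brascamp and Lieb \cite{BrL}. Indeed, by Pr\'ekopa's theorem, the finite-dimensional marginals of $1_B\gamma$ have log-concave densities with respect to those of $\gamma$. The general case follows by density. We obtain
\begin{equation}\label{diff}
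\Psi(\tau_2)-\Psi(\tau_1)\leq\int_{\tau_1}^{\tau_2}\Big(C-\frac{\ell w_B}2D(\phi_\tau)\Big)d\tau,
\end{equation}
with $C$ independent of $\ell$ and $B$.

Both sides of \eqref{diff} are continuous with respect to the initial density in $L^1(\gamma)$. The additional assumption on $g$ can therefore be dropped. Summing over the intervals between jumps, we get \eqref{diff} for all $0\leq\tau_1\leq\tau_2\leq1$.

\medskip
\noindent{\bf Conclusion}

By Proposition \ref{Pent}, $\Ent(g_\tau\gamma|\gamma)\leq K':=2K_1(K+1)$. The set $\Gamma_\tau=\{g_\tau\geq1/2\}$ has mass at least $1/2$ under $g_\tau\gamma$. The entropy inequality gives
$$
\tfrac12\log\frac1{\gamma(\Gamma_\tau)}\leq K'+\log2,\qquad\text{that is,}\qquad\gamma(\Gamma_\tau)\geq\theta:=\tfrac14e^{-2K'}.
$$
On $\Gamma_\tau$ we have $f_\tau\geq1/2$, hence $\phi_\tau\leq\ell^{-1}\log3$.

Put $a=\delta z/2$, and choose $B$ with $\gamma(X\setminus B)\leq\min(\theta,a)/2$. Assume that $\ell^{-1}\log3\leq a/4$. If $\Psi(\tau)\geq a$, the mean of $\phi_\tau$ on $B$ is at least $a/2$. On the other hand, $\phi_\tau\leq a/4$ on $B\cap\Gamma_\tau$, which has measure at least $\theta/2$. So
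$$
D(\phi_\tau)\geq\theta a^2/32\quad\text{whenever }\Psi(\tau)\geq a.
$$
For $\ell=\ell(K,\delta)$ large enough, \eqref{diff} shows that $\Psi$ decreases at speed at least $2$ as long as $\Psi\geq a$. Since $\Psi(0)\leq1$, we must have $\Psi(1)\leq a$.

Finally, $\phi_1\geq1/2$ on $\{f_1\leq e^{-\ell}\}$. This set has $w_1\gamma$-measure at most $2a=\delta z$, hence normalized measure at most $\delta$. Outside it, the law of $u^h(1)/\sqrt{s(1)}$ dominates $e^{-\ell}w_1\gamma$. The proposition follows with $\varepsilon=ze^{-\ell}$.

\section{Proof of Proposition \ref{Pav}}

In finite dimensions, it is known that a large divergence-free drift restricts a diffusion to the first integrals of finite Dirichlet energy \cite{BHN}, \cite{CKRZ}, \cite{BvR}. We follow this idea. Since $\nabla V$ is unbounded, we first kill the process where $\nabla V$ is large. In this section, $\langle\cdot,\cdot\rangle$ and $\norm\cdot$ refer to $L^2(\rho)$, and $T>0$ is arbitrary.

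\medskip
\noindent{\bf A coercive form}

Fix $R\geq1$ and let $c_R=\max(R,|\nabla V|^2)$. This function is continuous on $X$ and grows polynomially. Let $\Vc$ be the completion of the smooth bounded cylindrical functions for the norm
$$
\norm f_\Vc^2=\int\big(|\nabla f|^2+c_Rf^2\big)d\rho.
$$
Multiplication by $e^{-V}$ maps $\Vc$ continuously into $\Dc=W^{1,2}(\gamma)\cap L^2(c_R\gamma)$, with $\nabla(e^{-V}f)=e^{-V}(\nabla f-f\nabla V)$. This formula also shows that $\Vc$ is embedded injectively in $L^2(\rho)$. The bilinear form
$$
\Ac(f,\varphi)=\int\big(\nabla f\cdot\nabla\varphi-f\,\nabla V\cdot\nabla\varphi+c_Rf\varphi\big)d\rho
$$
is bounded on $\Vc$, and $\Ac(f,f)\geq\frac12\norm f_\Vc^2$.

We recall the theorem of J.-L. Lions \cite[Chapter 3]{LM}. Let $\Vc_1$ be a closed subspace of $\Vc$, let $H_1$ be its closure in $L^2(\rho)$, and let $f_0\in H_1$. There is a unique $f\in L^2(0,T;\Vc_1)$ such that
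\begin{equation}\label{weak}
\langle f_\tau,\varphi\rangle+\int_0^\tau\Ac(f_\sigma,\varphi)\,d\sigma=\langle f_0,\varphi\rangle
\end{equation}
for all $\varphi\in\Vc_1$ and almost all $\tau$. This solution is continuous with values in $H_1$, and
\begin{equation}\label{ener}
\norm{f_\tau}^2+2\int_0^\tau\Ac(f_\sigma,f_\sigma)\,d\sigma=\norm{f_0}^2.
\end{equation}

Take first $\Vc_1=\Vc$, and put $g=Z_1^{-1}e^{-V}f$. For cylindrical $\varphi$,
$$
\langle f,\varphi\rangle=\int g\varphi\,d\gamma,\qquad\Ac(f,\varphi)=\int\big(\nabla g\cdot\nabla\varphi+c_Rg\varphi\big)d\gamma.
$$
Such $\varphi$ are dense in $\Dc$. So $g$ is the variational solution of $\partial_\tau g=(\Lc-c_R)g$ in $L^2(\gamma)$. By the Feynman--Kac formula and the reversibility of \eqref{OU}, $f_\tau\rho=g_\tau\gamma$ is the law of the process \eqref{OU}, started from $f_0\rho$ and killed at the rate $c_R$.

\medskip
\noindent{\bf Estimates independent of $\alpha$}

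Let $I$ be the closed subspace of $L^2(\rho)$ consisting of the functions which are invariant under every $\Phi_t$. Put $\Vc_0=\Vc\cap I$, and let $H_0$ be its closure in $L^2(\rho)$. Note that $1\in\Vc_0$.

Consider $u^h$, started from $\rho$ and killed at the rate $c_R$. Its law has a density $f^{\alpha,h}_\tau$ with respect to $\rho$. Between the jumps, this density solves the problem above. At a jump it is composed with $\Phi_{-h/\alpha}$, which changes neither its norm nor its scalar product with an element of $I$. Therefore it satisfies \eqref{ener}, and \eqref{weak} for $\varphi\in\Vc_0$, with $f_0=1$ and for all $\tau$.

Let $h\to0$. By Lemma \ref{Lsplit} and \eqref{ener}, $f^{\alpha,h}_\tau$ converges weakly in $L^2(\rho)$, for each $\tau$, to the function $f^\alpha_\tau$ defined by
$$
\langle f_\tau^\alpha,\varphi\rangle=\E\Big(\varphi(u(\tau))\exp\Big(-\int_0^\tau c_R(u(\sigma))\,d\sigma\Big)\Big).
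$$
Here $u$ solves \eqref{Eslow} and $u(0)$ has law $\rho$. The convergence also holds weakly in $L^2(0,T;\Vc)$. Thus $f^\alpha$ satisfies \eqref{weak} for all $\varphi\in\Vc_0$ and all $\tau$, and
\begin{equation}\label{ener2}
\norm{f^\alpha_\tau}^2+2\int_0^\tau\Ac(f^\alpha_\sigma,f^\alpha_\sigma)\,d\sigma\leq1.
\end{equation}

\medskip
\noindent{\bf The limit $\alpha\to0$}

Let $f$ be a weak limit point of $f^\alpha$ in $L^2(0,T;\Vc)$. We first check that it takes its values in $\Vc_0$. Let $t>0$, and let $\varphi$ be bounded and continuous on $X$. By the Markov property,
$$
\langle f^\alpha_{\tau+\alpha t},\varphi\rangle=\langle f_\tau^\alpha,\varphi_\alpha\rangle,\qquad\varphi_\alpha(u_0)=\E_{u_0}\Big(\varphi(u(\alpha t))\,e^{-\int_0^{\alpha t}c_R(u)d\sigma}\Big).
$$
In the original time, $u(\alpha t)$ is the solution of \eqref{Eq} at time $t$. By Gronwall's lemma, this solution converges in probability to that of \eqref{NLS}, uniformly on $[0,t]$. So $\varphi_\alpha\to\varphi\circ\Phi_t$ pointwise and boundedly, hence in $L^2(\rho)$.

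Integrating against $\chi\in C_c^\infty(0,T)$ and passing to the limit, we find
$$
\int_0^T\chi(\tau)\,\langle f_\tau,\varphi-\varphi\circ\Phi_t\rangle\,d\tau=0.
$$
Thus $\int\chi f\,d\tau\in I$ for every $\chi$, and $f\in L^2(0,T;\Vc_0)$.

Identity \eqref{weak} passes to the limit for $\varphi\in\Vc_0$. Hence $f$ is the unique solution given by Lions' theorem with $\Vc_1=\Vc_0$ and $f_0=1$. This is the averaged equation. In particular, the whole family $f^\alpha$ converges weakly to $f$.

Fix $\tau$. By \eqref{weak}, $\langle f^\alpha_\tau,\varphi\rangle\to\langle f_\tau,\varphi\rangle$ for $\varphi\in\Vc_0$. This extends to $\varphi\in H_0$, and in particular to $\varphi=f_\tau$. By \eqref{ener2}, weak lower semicontinuity and the equality \eqref{ener} for $f$,
$$
\limsup_{\alpha\to0}\norm{f^\alpha_\tau}^2\leq1-2\int_0^\tau\Ac(f_\sigma,f_\sigma)\,d\sigma=\norm{f_\tau}^2.
$$
Therefore $f^\alpha_\tau\to f_\tau$ strongly in $L^2(\rho)$.

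\medskip
\noindent{\bf Removal of the killing}

We have $0\leq c_R-R\leq R^{-1}|\nabla V|^4$. So $\Sc_\tau^*\rho-e^{R\tau}f^\alpha_\tau\rho$ is a positive measure, and by \eqref{mom} its mass is at most
$$
\frac1R\int_0^\tau\E|\nabla V(u(\sigma))|^4d\sigma\leq\frac{C\tau}R.
$$
Writing $f^R$ for the solution of the averaged equation, we get
$$
\limsup_{\alpha\to0}\norm{\Sc^*_\tau\rho-e^{R\tau}f_\tau^R\rho}_{var}\leq\frac{C\tau}R.
$$
As $R$ is arbitrary, $\Sc_\tau^*\rho$ converges in total variation. Its limit $\bar\rho_\tau$ is also the limit, as $R\to\infty$, of the invariant measures $e^{R\tau}f^R_\tau\rho$. This proves Proposition \ref{Pav}. It also identifies the inviscid limit:
$$
\nu_0=\lim_{\tau\to\infty}\ \lim_{R\to\infty}\ e^{R\tau}f_\tau^R\,\rho.
$$

\section{Proof of the Foias--Prodi estimate}

We return to the original time and assume (C). As in \cite{DO}, the low modes are controlled through the noise, and the high modes are shown not to be amplified. We use a feedback control, as in \cite{Ha}. The non-resonance of the conjugate term below is also exploited in \cite{LLS}.

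We may suppose that $\Hc_1(u_0),\Hc_1(u_0')<K$, since otherwise the estimate is trivial. Put
$$
L=K^3,\qquad\delta=K^{-48},\qquad N=\lceil K^{25}\rceil.
$$
Let $u$ solve \eqref{Eq} with $u(0)=u_0$. Let $u'$ solve \eqref{Eq} with the same noise, the initial condition $u_0'$, and the additional drift $1_{[0,\sigma]}LP_N(u-u')$. The stopping time $\sigma$ is the minimum of $t$ and of the first time $t'$ at which one of the three quantities
$$
\Hc_1(u(t')),\qquad\Hc_1(u'(t')),\qquad\sup_{\substack{t_0<t_1\leq t'\\t_1-t_0\leq1}}\frac{\norm{bW(t_1)-bW(t_0)}_0}{(t_1-t_0)^{1/4}}
$$
reaches $K$.

\medskip
\noindent{\bf Estimate of the difference}

On $[0,\sigma]$, the difference $r=u-u'$ satisfies
$$
\partial_tr+\alpha r+\i Ar+LP_Nr=\i\,(ar+\omega\bar r),\qquad a=\pm(|u|^2+|u'|^2),\quad\omega=\pm uu'.
$$
The function $a$ is real, and $|a|_\infty+|\omega|_\infty\leq CK$. Put $y=Q_Nr$ and $S=\sup_{[0,\sigma]}\norm r_0^2$. Since $|\int\omega(\bar r^2-\bar y^2)dx|\leq CK\norm{P_Nr}_0\norm r_0$, Young's inequality gives
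\begin{equation}\label{er}
\frac d{dt}\norm r_0^2\leq CK^2L^{-1}S+2\,\Re\int_0^1\i\omega\bar y^2dx.
\end{equation}

Consider an interval $[t_0,t_1]\subset[0,\sigma]$ of length at most $\delta$, and let $t'$ belong to it. Duhamel's formula gives
$$
\norm{y(t')-y_0(t')}_0\leq CK\delta\sqrt S,\qquad y_0(t')=e^{-\i A(t'-t_0)}y(t_0).
$$
By their equations, the increments of $u$ and $u'$ on this interval are at most $CK^4\delta^{1/4}$ in the norm $\norm\cdot_{-1}$. Using $|v|_\infty\leq C\norm v_{-1}^{1/4}\norm v_1^{3/4}$, we deduce
$$
|\omega(t')-\omega(t_0)|_\infty\leq CK^2\delta^{1/16}.
$$

For $v\in Q_NH^0$, set
$$
J(v)=\int_0^\infty\int_0^1\omega(t_0)\,\big(e^{-sA}\bar v\big)^2dx\,ds.
$$
Then $|J(v)|\leq CK\lambda_N^{-1}\norm v_0^2$. In the basis $(e_n)$, the integration in $s$ divides the coefficient of $\bar v_n\bar v_{n'}$ by $\lambda_n+\lambda_{n'}$. Hence
$$
\frac d{dt'}J(y_0(t'))=\int_0^1\i\,\omega(t_0)\,\bar y_0(t')^2dx.
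$$
These estimates imply
$$
\Big|\int_{t_0}^{t_1}\int_0^1\omega\bar y^2dx\,dt'\Big|\leq C\big(K^2\delta^{17/16}+K\lambda_N^{-1}\big)S.
$$
Any subinterval of $[0,\sigma]$ is a union of at most $2\sqrt K/\delta$ such intervals. Integrating \eqref{er}, we obtain
$$
S\leq\norm{r(0)}_0^2+C\sqrt K\Big(\frac{K^2}L+K^2\delta^{1/16}+\frac K{\delta\lambda_N}\Big)S\leq\norm{r(0)}_0^2+CK^{-1/2}S.
$$
If $K_0$ is large enough, it follows that $S\leq2\norm{r(0)}_0^2$.

\medskip
\noindent{\bf Conclusion}

The process $u'$ solves \eqref{Eq} with $W$ replaced by $W+\int_0^\cdot\zeta\,dt'$, where $\zeta=1_{[0,\sigma]}(2\alpha)^{-1/2}Lb^{-1}P_Nr$. By \eqref{Hb},
$$
\int_0^t\norm\zeta_0^2dt'\leq Ct\alpha^{-1}L^2N^{2m}S\leq CK^{50m+7}\norm{r(0)}_0^2.
$$
Put $q=25m+4$. By Girsanov's theorem and Pinsker's inequality, the law of the path $u'$ is within $CK^q\norm{r(0)}_0$, in total variation, of the law of the uncontrolled solution starting from $u_0'$.

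The third quantity in the definition of $\sigma$ has expectation at most $C(1+t)$ at time $t$. Together with \eqref{max}, this gives
$$
\P(\sigma<t)\leq CK^{-1/2}\big(\Hc_1(u_0)+\Hc_1(u_0')\big)+CK^q\norm{r(0)}_0.
$$
On the event $\{\sigma=t\}$ we have $\norm{u(t)-u'(t)}_0\leq\sqrt2\norm{r(0)}_0$. Proposition \ref{PFP} follows from these three bounds.

\end{document}
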